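\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\bH{{\bf H}}
\def\bA{{\bf A}}
\def\cA{{\cal A}}
\def\cB{{\cal B}}
\def\cR{{\cal R}}
\def\cH{{\cal H}}
\def\p{\partial}
\def\z{\zeta}
\def\e{\epsilon}
\def\dist{{\rm dist}}

\begin{document}

\title{Singular Sets of Positive Measure in Mean Curvature Flow of Lagrangian Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that there is no interior partial regularity theorem for almost calibrated Lagrangian mean curvature flow. For every $n\geq2$ we construct a smooth flow, properly immersed in a ball of $\C^n$ and with arbitrarily small phase, which becomes singular at every point of its limit at the first singular time. When $n=2$, the singular set can be any compact connected planar set. We also construct an integral Brakke flow, a limit of smooth almost calibrated flows, whose support has no regular point for a set of times of positive measure. Hence the unit density hypothesis cannot be removed from Brakke's regularity theorem. The same phenomena occur for immersed surfaces in $\R^3$ and for embedded surfaces in $\R^6$.
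\end{abstract}

\section{Introduction}

Equip $\C^n$ with its flat metric, its complex structure $J$, the K\"ahler form $\omega=\langle J\cdot,\cdot\rangle$ and a parallel holomorphic volume form $\Omega$ of unit length. On an oriented Lagrangian submanifold $\Sigma$ the phase $\theta$ and the mean curvature vector $\bH$ satisfy
\begin{equation}\label{phase}
\Omega|_\Sigma=e^{i\theta}d\mu,\qquad \bH=J\nabla\theta
\end{equation}
(see [HL]). One calls $\Sigma$ {\it almost calibrated} if $\cos\theta>0$. A smooth family of immersions $F(\cdot,t)$, with images $\Sigma_t$ and area measures $\mu_t$, is a mean curvature flow if
\begin{equation}\label{mcf}
(\p_tF)^\perp=\bH .
\end{equation}
We speak of a flow {\it in} an open set if the $\Sigma_t$ are properly immersed and have no boundary there. Suppose the flow is smooth for $t<T$. Then $(X_0,T)$ is a {\it singular point} if the second fundamental form $\bA$ is unbounded in every space-time neighborhood of it. The {\it tangent cones} at $(X_0,T)$ are the subsequential limits, as measures, of $\lambda(\Sigma_{T+\lambda^{-2}s}-X_0)$ for $s<0$ and $\lambda\to\infty$.

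Chen and Li [CL] proved that the tangent cones of a compact almost calibrated flow are stationary Lagrangian integral currents, and finite unions of planes when $n=2$. Neves [N] showed that they are unions of special Lagrangian cones. Singularities with particular tangent cones of multiplicity one are now well understood; see [LSS], [LS], [Sz] and [SS].

A main reason for studying tangent cones is to prove that the singular set is small, so that one may hope to continue the flow and construct minimal Lagrangian submanifolds. A special Lagrangian current is smooth outside a set of codimension two, by Almgren's theorem [Al]. For flows, White's stratification [Wh] gives no gain at points where a tangent cone is a plane of higher multiplicity. Brakke's theorem ([B], 6.12; see also [KT]) says that at almost every time the singular set has ${\cal H}^n$-measure zero, provided the flow has unit density. Its version at the first singular time ([E], Chapter 5) also assumes unit density. These results are all local. For closed embedded surfaces in $\R^3$, higher multiplicity was ruled out by Bamler and Kleiner [BK]. In general it has remained a basic question whether the singular set must at least have measure zero.

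In this paper we answer the local question in the negative. In $\C^2$ we take $\Omega=i\,dz_1\wedge dz_2$ and
$$
\iota(z)=(z,\bar z)/\sqrt2,\qquad P=\iota(\C).
$$
Then $P$ is a Lagrangian plane of phase zero, which we identify with $\C$ by the isometry $\iota$. We write $B_r$ for the open ball of radius $r$ about the origin. Our main result is

\begin{theorem}\label{main}
Let $K\subset P\cap\overline{B}_1$ be nonempty, compact and connected, and let $\delta>0$. There is a smooth mean curvature flow $\Sigma_t$, $0\leq t<1$, of immersed compact Lagrangian discs in $\C^2$, with boundaries outside $\overline B_2$ and with $\Sigma_0$ embedded, such that:

(i) For all $t$, all $X\in B_2$ and all $r\leq1/4$,
$$
|\theta|\leq\delta,\quad \int_{\Sigma_t}|\bH|^2\leq\delta,\quad
\int_{\Sigma_t}|\bA|^2\leq4\pi+\delta,\quad \mu_t(B_r(X))\leq(2+\delta)\pi r^2 .
$$

(ii) $\mu_t\to2\,\cH^2\lfloor P$ in $B_2$ as $t\to1$. For each $X_0\in P\cap B_2$, the only tangent cone at $(X_0,1)$ is $P$ with multiplicity two.

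(iii) The singular set in $B_2$ at time $1$ is exactly $K$. Near any other point of $P\cap B_2$ the flow is a union of two graphs which extend smoothly through $t=1$.
\end{theorem}

Taking $K=P\cap\overline B_1$ and forming the product with $\R^{n-2}\subset\C^{n-2}$, we obtain

\begin{corollary}
For every $n\geq2$ and $\delta>0$ there is a smooth Lagrangian mean curvature flow in the unit ball of $\C^n$, with $|\theta|\leq\delta$, which at its first singular time converges to a double $n$-disc and is singular at every point of that disc.
\end{corollary}

To test Brakke's theorem we need many singular times. Call a space-time point of a Brakke flow {\it regular} if near it the flow is a finite sum of smooth embedded mean curvature flows. This definition is generous: sheets are allowed to cross, touch or coincide.

\begin{theorem}\label{brakke}
Let $K$ and $\delta$ be as above, and let $E\subset\R$ be nonempty, compact and nowhere dense. There is an integral Brakke flow $\mu_t$, $t\in\R$, in $B_2\subset\C^2$ whose set of non-regular points is exactly $K\times E$. It satisfies Brakke's inequality with equality, and it is a limit of smooth Lagrangian mean curvature flows with $|\theta|\leq\delta$. For $t\in E$ we have $\mu_t=2\,\cH^2\lfloor P$.
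\end{theorem}

Let $K$ be the unit disc, and let $E\subset[0,1]$ be a Cantor set of measure close to one. Then for all $t\in E$ no point of the support in $B_1$ is regular. So Brakke's theorem is false without unit density, and by taking products it is false in every dimension $n\geq2$.

The construction is not special to Lagrangian flows. Neither codimension one alone nor embeddedness alone restores partial regularity.

\begin{theorem}\label{other}
Theorems \ref{main} and \ref{brakke}, without the Lagrangian condition and the bound on $\theta$, also hold in the following two settings.

(a) The discs are immersed in $\R^3$. Here the multiplicity, the number of graphs and the area ratio $2$ become $3$, the constant $4\pi$ becomes $8\pi$, and $\Sigma_0$ is only immersed.

(b) The discs lie in $\R^6$, and all the smooth flows in the statements are embedded at every time.
\end{theorem}

We know of no earlier smooth flow whose singular set at the first singular time has positive measure. Simon [Si2] constructed stable minimal hypersurfaces with prescribed singular sets of high codimension, using smooth non-analytic metrics. Our ambient metric is flat and our time slices are real analytic. On the other hand, our surfaces have a moving boundary outside the ball, and the method needs it. We do not decide whether a closed submanifold can develop a singular set of positive measure. The theorems show that no local argument can exclude this.

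The discs are thin smoothings of the branched cover $\z\mapsto\beta(t)+\z^2$ of $P$. Their curvature concentrates at the point $\beta(t)$. We show that this point can follow a prescribed path, however fast, if the disc is thin enough. The disc can also be made as much thinner as we please in the same time. We then let $\beta(t)$ run through $K$ infinitely often.

Two classical ideas enter. One is to solve a parabolic equation by a power series in space whose coefficients are Gevrey functions of time. This is the idea behind Tychonoff's example [T], and Gevrey functions of time are used in the same way for null controllability in [J] and [GL]. The other is the Weierstrass representation of Lagrangian surfaces, for which we follow H\'elein and Romon [HR]. The observation which joins them is that in conformal coordinates (\ref{mcf}) becomes a Goursat problem that does not degenerate at branch points.

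Section 2 sets up the spaces of series, and Section 3 solves the Goursat problem. In Section 4 we move the branch point. The three theorems are proved in Sections 5, 6 and 7.

\section{Power series with Gevrey coefficients}

This section contains all the estimates we need. Fix a compact time interval $\Lambda$. A function $c\in C^\infty(\Lambda)$ will be called {\it Gevrey} if
$$
\sum_{l\geq0}\sup_\Lambda|c^{(l)}|\,\frac{h^l}{(l!)^{3/2}}<\infty\quad\mbox{for some }h>0 .
$$
This class is closed under products and differentiation. It contains cut-off functions and monotone step functions, built for instance from $e^{-1/t^2}$. We always fix $h$ so small that the sum converges for the finitely many Gevrey functions in use and for their first derivatives.

\subsection{Two norms}

Consider series
$$
U=\sum_{j,k\geq0}U_{jk}(t)\frac{\z^j\chi^k}{j!\,k!},\qquad U_{jk}\in C^\infty(\Lambda,\C).
$$
We say that $U$ has {\it order} $\geq m$ if $U_{jk}=0$ for $j+k<m$. The variable $\chi$ stands for $\bar\z$. Accordingly we define $\bar U$ by $(\bar U)_{jk}=\overline{U_{kj}}$, and call $U$ real if $\bar U=U$. Put
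$$
[U]_{m,l}=\max_{j+k=m}\sup_\Lambda|\p_t^lU_{jk}|,\qquad
N(m,l)=m!\left(\frac{(l+\lfloor m/2\rfloor)!}{\lfloor m/2\rfloor!}\right)^{3/2}.
$$
Let $\cA\subset\cB$ be the Banach spaces defined by the norms
$$
\|U\|_\cA=\sum_{m,l}[U]_{m,l}\frac{5^mh^l}{N(m,l)},\qquad
\|U\|_\cB=\sum_{m,l}[U]_{m,l}\frac{5^mh^l}{N(m+1,l)} .
$$
For fixed $l$ the quotient $N(m+1,l)/m!$ grows polynomially in $m$. Hence a series in $\cA$ or $\cB$ converges, with all its derivatives, for $|\z|+|\chi|<5$. Its norm controls every $C^k$ norm on compact subsets of this region. In particular, setting $\chi=\bar\z$ gives a smooth function on $D\times\Lambda$, where
$$
D=\{\z\in\C:|\z|\leq2\}.
$$
This function determines the series.

\begin{lemma}\label{algebra}
$\|UV\|_\cA\leq\|U\|_\cA\|V\|_\cA$ and $\|UV\|_\cB\leq\|U\|_\cB\|V\|_\cA$.
\end{lemma}
{\it Proof:} Write $N(m,l)=m!\,l!\,W(m,l)$, so that
$$
W(m,l)=\binom{l+\lfloor m/2\rfloor}{l}^{3/2}(l!)^{1/2}.
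$$
Concatenation of lattice paths gives $\binom{l+k}{l}\binom{l'+k'}{l'}\leq\binom{l+l'+k+k'}{l+l'}$. It follows that
$$
W(m,l)\,W(m',l')\leq W(m+m',l+l').
$$
By the Leibniz rule and Vandermonde's identity,
$$
\frac{[UV]_{m,l}}{m!\,l!}\leq\sum_{m'+m''=m}\ \sum_{l'+l''=l}
\frac{[U]_{m',l'}}{m'!\,l'!}\,\frac{[V]_{m'',l''}}{m''!\,l''!}.
$$
This proves the first inequality. For the second, use
$$
(m+1)W(m+1,l)\geq(m'+1)W(m'+1,l')\,W(m'',l'').
$$
\hfill Q.E.D.

\subsection{Integral operators}

Let $I_\z$ and $I_\chi$ denote integration from $0$ in $\z$ and in $\chi$. For a one-form $\alpha=\alpha_1d\z+\alpha_2d\chi$ set
$$
\cR\alpha=\int_0^1\big(\z\,\alpha_1(s\z,s\chi,t)+\chi\,\alpha_2(s\z,s\chi,t)\big)\,ds .
$$
If $\alpha$ is closed, then $d\cR\alpha=\alpha$. The norm of a form or of a vector will be the sum of the norms of its components.

\begin{lemma}\label{operators}
(a) $I_\z$, $I_\chi$ and $\cR$ are bounded from $\cB$ to $\cA$ and raise the order by one. The operator $\p_\z$ is bounded from $\cA$ to $\cB$.

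(b) If $U$ and $\alpha$ have order $\geq m$, then
$$
\|U\|_\cB\leq\frac{\|U\|_\cA}{m+1},\qquad
\|\p_tI_\z U\|_\cB\leq\frac{5\|U\|_\cA}{h\sqrt{m+1}},\qquad
\|\p_t\cR\alpha\|_\cB\leq\frac{5\|\alpha\|_\cA}{h\sqrt{m+1}} .
$$
\end{lemma}
{\it Proof:} The operators $I_\z$, $I_\chi$ and $\p_\z$ only shift the coefficients $U_{jk}$, and
$$
(\cR\alpha)_{jk}=\frac{j\,(\alpha_1)_{j-1,k}+k\,(\alpha_2)_{j,k-1}}{j+k}.
$$
This gives (a). The first inequality in (b) holds because $N(m+1,l)\geq(m+1)N(m,l)$. For the other two, note that $[\p_tI_\z U]_{m+1,l}\leq[U]_{m,l+1}$, that the same holds for $\cR$, and that
$$
\frac{N(m+2,l)}{N(m,l+1)}=\frac{(m+1)(m+2)}{(\lfloor m/2\rfloor+1)^{3/2}}\geq\sqrt{m+1}.
$$
\hfill Q.E.D.

\begin{definition}
{\em A real linear operator ${\cal T}$ on tuples of series in $\cA$ is a {\it Volterra operator} with constant $C$ if, whenever $U$ has order $\geq m$, the series ${\cal T}U$ has order $\geq m+1$ and $\|{\cal T}U\|_\cA\leq C(m+1)^{-1/2}\|U\|_\cA$.}
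\end{definition}

For such an operator,
\begin{equation}\label{volterra}
\|{\cal T}^k\|\leq C^k/\sqrt{k!}\,.
\end{equation}
Thus $1-{\cal T}$ is invertible, however large $C$ may be. This is what will let the branch point move at any speed.

\section{A Weierstrass representation for the flow}

Let $a,b$ be complex functions and $\theta$ a real function of $\z$, and write $\chi=\bar\z$. Define a $\C^2$-valued one-form
\begin{equation}\label{sigma}
\sigma=e^{i\theta/2}\big(a\,d\z-\bar b\,d\chi,\ \ b\,d\z+\bar a\,d\chi\big).
\end{equation}
Suppose that
\begin{equation}\label{dirac}
a_\chi=-\frac i2\,\theta_\z\,\bar b,\qquad b_\chi=\frac i2\,\theta_\z\,\bar a .
\end{equation}
These equations and their conjugates give
$$
(e^{i\theta/2}a)_\chi=-(e^{i\theta/2}\bar b)_\z,\qquad(e^{i\theta/2}b)_\chi=(e^{i\theta/2}\bar a)_\z,
$$
so $\sigma$ is closed. If $dF=\sigma$ and $\z=x_1+ix_2$, then substituting (\ref{sigma}) gives
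\begin{equation}\label{weier}
F^*\omega=0,\qquad|dF|^2=\rho\,|d\z|^2,\qquad F^*\Omega=e^{i\theta}\rho\,dx_1\wedge dx_2,
\end{equation}
where $\rho=2(|a|^2+|b|^2)$. So wherever $(a,b)\neq0$, the map $F$ is a conformal Lagrangian immersion with phase $\theta$ (cf. [HR]).

Now let everything depend on $t$, and put $V=(V_1,V_2)=\p_tF$. Since $\omega(X,Y)={\rm Im}\sum\bar X_jY_j$, we have $\omega(dF,V)=p\,d\z+\bar p\,d\chi$, where
\begin{equation}\label{p}
p=\frac1{2i}\Big(e^{-i\theta/2}(aV_2-bV_1)-e^{i\theta/2}(a\bar V_1+b\bar V_2)\Big).
\end{equation}
By (\ref{phase}), the flow equation (\ref{mcf}) says that $\omega(dF,V)=d\theta$, that is,
\begin{equation}\label{flow}
\theta_\z=p .
\end{equation}
Nothing in (\ref{dirac}), (\ref{p}) or (\ref{flow}) is divided by $\rho$. We can therefore perturb from a branched cover.

\begin{proposition}\label{goursat}
Let $\beta:\Lambda\to\C$ be Gevrey. Let $a_0,b_0\in\cA$ be independent of $\chi$, with $(a_0,b_0)$ sufficiently close to $(\sqrt2\,\z,0)$. Then there are series $a,b,\theta,F$ in $\cA$, with $\theta$ real, which depend smoothly on $(a_0,b_0)$ and have the following properties.

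(a) They satisfy $dF=\sigma$, (\ref{dirac}) and (\ref{flow}). On $\chi=0$ we have $(a,b)=(a_0,b_0)$. At $\z=\chi=0$ we have $\theta=0$ and $F=\iota(\beta)$.

(b) If $(a_0,b_0)=(\sqrt2\,\z,0)$, then $\theta=0$ and $F=\iota(\beta+\z^2)$.

(c) If $a_0,b_0$ have no common zero on $D\times\Lambda$, then $F$ is a mean curvature flow of conformal Lagrangian immersions of $D$, with phase $\theta$.

(d) If $\beta,a_0,b_0$ are independent of $t$ on a subinterval of $\Lambda$, then $(a,b,\theta)=(a_0,b_0,0)$ on that subinterval.
\end{proposition}
{\it Proof:} For any $U=(a,b,\theta)$ in $\cA$ with $\theta$ real, define $\sigma$ by (\ref{sigma}) and set
$$
F=\iota(\beta)+\cR\sigma,\qquad V=\p_tF .
$$
Define $p$ by (\ref{p}), and put
$$
\Theta=\cR(p\,d\z+\bar p\,d\chi),\qquad
\Phi(U)=\Big(-\frac i2I_\chi(\Theta_\z\bar b),\ \frac i2I_\chi(\Theta_\z\bar a),\ \Theta\Big).
$$
By Lemmas \ref{algebra} and \ref{operators}, the series $\sigma,F,\Theta,\Phi(U)$ lie in $\cA$, and $V,p,\Theta_\z$ lie in $\cB$. The map $\Phi$ is smooth, since it is composed of bounded multilinear maps and the exponential of a Banach algebra. We shall solve
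\begin{equation}\label{fixed}
U=(a_0,b_0,0)+\Phi(U).
\end{equation}

At $U^*=(\sqrt2\,\z,0,0)$ we have $F=\iota(\beta+\z^2)$ and $V=\iota(\beta')$. Thus $V_2=\bar V_1$, so $p=0$, $\Theta=0$ and $\Phi(U^*)=0$.

We claim that $D\Phi(U^*)$ is a Volterra operator. Let $\dot U$ be a variation of order $\geq m$ and of norm one. Then $\dot\sigma$ has order $\geq m$ and bounded $\cA$-norm. By Lemma \ref{operators}(b), both $\dot U$ and $\dot V=\p_t\cR\dot\sigma$ have $\cB$-norm at most $C(m+1)^{-1/2}$. At $U^*$ the vector $V$ lies in $\cA$. Hence $\dot p$ is a combination of the components of $\dot U,\dot V$ and their conjugates, with fixed coefficients in $\cA$. So $\dot p$, and therefore $\dot\Theta_\z$, has order $\geq m$ and $\cB$-norm at most $C(m+1)^{-1/2}$. Since $\Theta=0$ at $U^*$, Lemma \ref{operators}(a) proves the claim.

By (\ref{volterra}) and the inverse function theorem, (\ref{fixed}) has a solution near $U^*$ which depends smoothly on $(a_0,b_0)$. It satisfies (b).

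For this solution $\theta=\Theta$, so (\ref{dirac}) holds. Hence $\sigma$ is closed and $dF=\sigma$. By (\ref{weier}), $F^*\omega=0$ on every time slice. Differentiating in $t$ shows that $\omega(dF,V)=p\,d\z+\bar p\,d\chi$ is closed. It is therefore equal to $d\Theta$, which is (\ref{flow}). The other assertions in (a) are clear from (\ref{fixed}).

To prove (c), substitute (\ref{flow}) in (\ref{dirac}). The expression (\ref{p}) is linear in $(a,b)$. If we regard $\bar a,\bar b,\theta,V,\bar V$ as known holomorphic functions of $(\z,\chi)$, then for fixed $\z$ and $t$ we obtain a homogeneous linear ordinary differential equation for $(a,b)$ in the variable $\chi$. Its initial value at $\chi=0$ is not zero. So $(a,b)\neq0$ at $\chi=\bar\z$, and (c) follows from (\ref{weier}) and (\ref{flow}).

Finally, if $U-U'$ has order $\geq m$ on a subinterval, then $\Phi(U)-\Phi(U')$ has order $\geq m+1$ there. So (\ref{fixed}) has at most one solution on any subinterval. In the situation of (d), the triple $(a_0,b_0,0)$ has $V=0$ and is a solution. \hfill Q.E.D.

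\section{Moving the branch point}

From now until Section 7 we set $Q=2$. For a path $\beta$ write
$$
F^\beta(\z,t)=\iota(\beta(t)+\z^Q).
$$
Fix a point $\beta_0\in K$. The constant data $\beta=\beta_0$, $(a_0,b_0)=(\sqrt2\,\z,\e)$ with $\e>0$ give the special Lagrangian disc
$$
S_\e(\z)=\iota(\beta_0+\z^2)+\e\,(-\bar\z,\z).
$$
It is embedded, because the second term is orthogonal to $P$. The next proposition joins two such discs by a flow.

\begin{proposition}\label{move}
Let $\Lambda=[t_-,t_+]$, and let $\beta:\Lambda\to\C$ be Gevrey and equal to $\beta_0$ near $t_\pm$. Let $k\geq2$ and $\eta>0$. There is $\e_*>0$ such that for all $\e_-,\e_+\in(0,\e_*)$ there is a smooth mean curvature flow $F$ on $D\times\Lambda$, by conformal immersions, such that:

(a) $F(\cdot,t)=S_{\e_\pm}$ for $t$ near $t_\pm$;

(b) $\|F-F^\beta\|_{C^k(D\times\Lambda)}\leq\eta$;

(c) $F(0,t)=\iota(\beta(t))$ and $|\bA|(0,t)\geq1/\eta$ for all $t\in\Lambda$;

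(d) $F(\cdot,t)$ is Lagrangian, with $|\theta|\leq\eta$.
\end{proposition}
{\it Proof:} Choose a Gevrey function $\kappa:\Lambda\to[0,1]$ equal to $0$ near $t_-$ and to $1$ near $t_+$. Put
\begin{equation}\label{eps}
\e(t)=(1-\kappa(t))\,\e_-+\kappa(t)\,\e_+>0 .
\end{equation}
Then $\|\e\|_\cA\leq C\e_*$, whatever the ratio $\e_+/\e_-$. Apply Proposition \ref{goursat} to $(a_0,b_0)=(\sqrt2\,\z,\e(t))$. For small $\e_*$ this gives everything except the lower bound on the curvature.

By (\ref{sigma}), the complex bilinear extension of $\omega$ satisfies
$$
|\omega(F_{\z\z},F_\z)|=|a_\z b-ab_\z| .
$$
The left side is a component of the second fundamental form, and is at most $C|\bA|\rho^{3/2}$. At the origin $a=0$, $a_\z=\sqrt2$, $b=\e$ and $\rho=2\e^2$. Hence $|\bA|(0,t)\geq c\,\e(t)^{-2}\geq c\,\e_*^{-2}$. \hfill Q.E.D.

\section{The singular set at the first singular time}

In this section we join infinitely many of these flows. We work with a general set $E$ as in Theorem \ref{brakke}, and deduce Theorem \ref{main} from the case $E=\{1\}$.

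Divide $\R\setminus E$ into compact intervals $\Lambda_1,\Lambda_2,\dots$ with disjoint interiors, locally finite in $\R\setminus E$, such that
$$
|\Lambda_i|\leq d_i:=\dist(\Lambda_i,E).
$$
Each end point belongs to exactly two intervals. If $t\in\Lambda_i$ and $\dist(t,E)\to0$, then $i\to\infty$.

The open $1/(2i)$-neighborhood of $K$ in $\C$ is connected. So it contains a polygonal loop based at $\beta_0$ which passes within $1/(2i)$ of every point of $K$. Running through each edge with a Gevrey step function, we get a Gevrey path $\beta_i:\Lambda_i\to\C$ which equals $\beta_0$ near the end points. Note that $|\beta_i|\leq3/2$. Put
$$
\delta_i=\min\{1/8,\ 1/i,\ d_i^{\,i}\}.
$$

\begin{lemma}\label{choice}
There are $k_i$ and $\eta_i$ such that every flow given by Proposition \ref{move} for $(\Lambda_i,\beta_i,k_i,\eta_i)$ has the following properties for $t\in\Lambda_i$.

(a) $|F-F^{\beta_i}|\leq\delta_i$, $|\theta|\leq\delta$ and $|\bA|(0,t)\geq i$. The boundary lies outside $\overline B_{9/4}$.

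(b) $\big|\int\phi\,d\mu_t-Q\int_P\phi\,d\cH^2\big|\leq\delta_i\|\phi\|_{C^1}$ for all $\phi\in C^1_0(B_2)$.

(c) $\int|\bH|^2\leq\delta$ and $\int|\bA|^2\leq4\pi(Q-1)+\delta$. Also $\mu_t(B_r(X))\leq(Q+\delta)\pi r^2$ for $X\in B_2$ and $r\leq1/4$.

(d) Over $Z_i=\{z:|z|\leq2,\ \dist(z,K)\geq1/i\}\times\Lambda_i$ the flow consists locally of exactly $Q$ graphs of functions $u(z,t)\in P^\perp$. All their derivatives of order $\leq i$ are bounded by $\delta_i$.
\end{lemma}
{\it Proof:} Take $k_i=i+2$. We show that each assertion holds when $\eta=\eta_i$ is small.

The map $F^{\beta_i}(\cdot,t)$ sends $\p D$ outside $B_{5/2}$ and covers $P\cap B_{5/2}$ exactly $Q$ times. This gives (a), and (b) follows from the area formula.

For a conformal flow with metric $\rho|d\z|^2$,
$$
\rho|\bH|^2=\rho|F_t|^2-\langle F_t,F_{x_1}\rangle^2-\langle F_t,F_{x_2}\rangle^2 .
$$
The right side is a polynomial in the first derivatives of $F$, and it vanishes for $F^{\beta_i}$. So $\int|\bH|^2\to0$ as $\eta\to0$. The total geodesic curvature of the boundary tends to $2\pi Q$. By the Gauss equation and the Gauss--Bonnet theorem, $\int|\bA|^2\to4\pi(Q-1)$.

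The monotonicity identity for surfaces ([Si1], (1.2)) gives, for any $\tau>0$ and $r\leq1/4$,
$$
r^{-2}\mu_t(B_r(X))\leq16(1+\tau)\,\mu_t(B_{1/4}(X))+C_\tau\int|\bH|^2 .
$$
Since $16\,\mu_t(B_{1/4}(X))\leq Q\pi+C\eta$, this completes (c).

Finally, $|z-\beta_i(t)|\geq1/(2i)$ on $Z_i$. So over a neighborhood of the compact set $Z_i$, the map $(\z,t)\mapsto(\beta_i(t)+\z^Q,t)$ is an unbranched $Q$-sheeted covering whose sheets stay away from $\p D$. This persists under $C^1$-small perturbations, and (d) follows from the inverse function theorem. \hfill Q.E.D.

\medskip
Let $\e_{*,i}$ be the constant of Proposition \ref{move} for these choices. To each end point assign a positive number smaller than the constants $\e_{*,i}$ of both intervals which contain it. Use these numbers as $\e_\pm$. By Proposition \ref{move}(a) the resulting flows fit together to give a smooth mean curvature flow $F$ on $D\times(\R\setminus E)$. For $t\in E$ we define $\mu_t=Q\,\cH^2\lfloor P$.

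\begin{proposition}\label{structure}
Let $T\in E$ and $X_0\in B_2$.

(a) If $X_0\in K$, then $|\bA|$ is unbounded in every neighborhood of $(X_0,T)$.

(b) If $X_0\notin K$, then near $(X_0,T)$ the family $\mu_t$ is zero or is a sum of $Q$ smooth graphical mean curvature flows.

(c) If $X_0\in P$, then for every $s$ the rescalings of $\mu_{T+\lambda^{-2}s}$ by $\lambda$ about $X_0$ converge to $Q\,\cH^2\lfloor P$ as $\lambda\to\infty$.
\end{proposition}
{\it Proof:} (a) Since $E$ is nowhere dense and $|\Lambda_i|\leq d_i$, there are intervals $\Lambda_i$, with $i\to\infty$, which shrink to $T$. Each contains a time $t_i$ with $|F(0,t_i)-X_0|\leq1/(2i)$. At that time $|\bA|(0,t_i)\geq i$.

(b) If $X_0\notin P$, the flow avoids a neighborhood of $(X_0,T)$ by Lemma \ref{choice}(a). Otherwise choose a closed disc $Z\subset(P\cap B_2)\setminus K$ about $X_0$. By Lemma \ref{choice}(d), for $t\notin E$ close to $T$ the flow over $Z$ consists of $Q$ graphs $u_1,\dots,u_Q$. We label the sheets continuously on each complementary interval of $E$, and put $u_j=0$ for $t\in E$.

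For $t\in\Lambda_i$ we have $\delta_i\leq\dist(t,E)^i$. Hence every derivative of $u_j$ is $O(\dist(t,E)^m)$ for every $m$. So the $u_j$ are smooth, vanish to infinite order on $Z\times E$, and solve the flow equation for all $t$ near $T$.

(c) Let $t=T+\lambda^{-2}s$. If $t\in E$ there is nothing to prove. Otherwise $t\in\Lambda_i$, where $d_i\leq\lambda^{-2}|s|$ and $i\to\infty$ as $\lambda\to\infty$. Apply Lemma \ref{choice}(b) to $\lambda^2\phi(\lambda(\cdot-X_0))$ for a fixed test function $\phi$. The error is at most $C\lambda^3(\lambda^{-2}|s|)^i$, which tends to zero. \hfill Q.E.D.

\medskip
\noindent{\it Proof of Theorem \ref{main}:} Take $E=\{1\}$ and the intervals with end points $1\pm2^m$, $m\in{\bf Z}$. Restrict the flow to $0\leq t<1$. Since $0$ is an end point, $\Sigma_0$ is one of the embedded discs $S_\e$. Part (i) and the convergence of $\mu_t$ are contained in Lemma \ref{choice}. The rest is Proposition \ref{structure}, where in (a) we use intervals to the left of $1$. \hfill Q.E.D.

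\section{Brakke flows with many singular times}

We now show that the family $\mu_t$, $t\in\R$, of the previous section has the properties stated in Theorem \ref{brakke}.

\medskip
\noindent{\it Proof of Theorem \ref{brakke}:} We first construct smooth flows $F^{(m)}$ on $D\times\R$. Choose
$$
0<\e^{(m)}<\min\{1/m,\ \e_{*,1},\dots,\e_{*,m}\}.
$$
An end point shared by two of the intervals $\Lambda_1,\dots,\Lambda_m$ keeps the number assigned to it. The other end points of these intervals receive $\e^{(m)}$. On $\Lambda_1,\dots,\Lambda_m$ we use the flows of Proposition \ref{move} with these values. At all other times we use the static disc $S_{\e^{(m)}}$. Each $F^{(m)}$ is a smooth Lagrangian mean curvature flow with $|\theta|\leq\delta$. By Lemma \ref{choice}, the area and $\int|\bH|^2$ are bounded uniformly in $m$ and $t$.

If $t\notin E$, then $F^{(m)}(\cdot,t)=F(\cdot,t)$ for all large $m$. If $t\in E$, then $F^{(m)}(\cdot,t)=S_{\e^{(m)}}$ is minimal, and its area measure converges to $\mu_t$ in $B_2$. For $\phi\in C_0^1(B_2\times\R)$, each $F^{(m)}$ satisfies
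\begin{equation}\label{identity}
\int\phi\,d\mu_{t_2}-\int\phi\,d\mu_{t_1}
=\int_{t_1}^{t_2}\!\!\int\big(\p_t\phi+\langle D\phi,\bH\rangle-\phi|\bH|^2\big)\,d\mu_t\,dt .
\end{equation}
By dominated convergence, (\ref{identity}) holds for the limit. Every time slice of the limit is a smooth immersed surface or a multiple plane. So $\mu_t$ is an integral Brakke flow in $B_2$, with equality in Brakke's inequality.

Points with $t\notin E$ are regular because the flow is smooth and immersed there. Points of $(B_2\setminus K)\times E$ are regular by Proposition \ref{structure}(b).

Suppose that a point of $K\times E$ were regular. Near it the flow would be a finite sum of smooth flows, whose curvatures are bounded in a smaller neighborhood. Two smooth surfaces have the same second fundamental form $\cH^2$-almost everywhere on their intersection. So for $t\notin E$ the curvature of $\Sigma_t$ would obey the same bound almost everywhere in that neighborhood, and then everywhere by continuity. This contradicts Proposition \ref{structure}(a). \hfill Q.E.D.

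\section{Hypersurfaces and embedded surfaces}

Sections 5 and 6 used only Proposition \ref{move} and the fact that the minimal discs $S_\e$ converge smoothly to $\iota(\beta_0+\z^Q)$ as $\e\to0$. To prove Theorem \ref{other}, it is therefore enough to establish Proposition \ref{move}(a)--(c) in $\R^3$ with $Q=3$, and by embeddings in $\R^6$ with $Q=2$. Now $\iota$ denotes the inclusion of $\C$ as the first coordinate plane.

\subsection{Conformal flows in Euclidean space}

Let a dot denote the complex bilinear product on $\C^d$. For $v\in\cA^d$ put
$$
F=\iota(\beta)+\cR(v\,d\z+\bar v\,d\chi),\qquad
\Gamma(v)=\frac12\Big((v\cdot\bar v)F_t-(F_t\cdot\bar v)v-(F_t\cdot v)\bar v\Big).
$$
For $v_0\in\cA^d$ independent of $\chi$, consider the equation
\begin{equation}\label{general}
v=v_0+I_\chi\Gamma(v).
\end{equation}

\begin{proposition}\label{goursat2}
Let $\beta$ be Gevrey. For $v_0$ close to $v^*=\p_\z F^\beta$, equation (\ref{general}) has a solution which depends smoothly on $v_0$ and equals $v^*$ when $v_0=v^*$. On any subinterval it is the only solution. It equals $v_0$ on a subinterval where $\beta$ and $v_0$ are independent of $t$. If $v_0\cdot v_0=0$ and $v_0\neq0$ on $D\times\Lambda$, then $F$ is a mean curvature flow of conformal immersions of $D$.
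\end{proposition}
{\it Proof:} If $F$ is a conformal immersion and $v=F_\z$, then $\rho=2v\cdot\bar v$ and $\Gamma(v)=\frac14\rho F_t^\perp$. The velocity of $F^\beta$ is tangent to $P$, so $\Gamma(v^*)=0$. This velocity lies in $\cA^d$. As in Proposition \ref{goursat}, Lemmas \ref{algebra} and \ref{operators} show that $I_\chi\Gamma$ is smooth and that its derivative at $v^*$ is a Volterra operator. This gives existence. Uniqueness on subintervals holds because $I_\chi\Gamma$ raises the order of differences. For static data, $v=v_0$ is a solution.

Since $\Gamma(v)$ is real, $v_\chi=\bar v_\z$, and so $F_\z=v$. The equation $v_\chi=\Gamma(v)$ is linear in $v$ when $\bar v$ and $F_t$ are regarded as known. It implies
$$
(v\cdot v)_\chi=-(F_t\cdot\bar v)\,(v\cdot v).
$$
Thus the conditions $v\neq0$ and $v\cdot v=0$ propagate from $\chi=0$, and $F$ is a conformal immersion. Finally $\frac14\rho\bH=F_{\z\chi}=\Gamma(v)=\frac14\rho F_t^\perp$. \hfill Q.E.D.

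\medskip
\noindent{\it Proof of Theorem \ref{other}(a):} With $\e(t)$ as in (\ref{eps}), use the Weierstrass data of Enneper's surface,
$$
v_0=\frac32\big(\z^2-\e^2,\ -i(\z^2+\e^2),\ 2\e\z\big).
$$
This vector is null and never zero. For $\e=0$ it equals $v^*$ with $Q=3$. Let $S_\e$ be the minimal disc given by constant $\e$ and $\beta=\beta_0$. Proposition \ref{goursat2} gives (a) and (b) of Proposition \ref{move}. At the origin the tangent plane is horizontal, $\rho=9\e^4$ and $F_{\z\z}=(0,0,3\e)$. So $|\bA|(0,t)\geq c\,\e^{-3}$, which gives (c). \hfill Q.E.D.

\subsection{Embeddedness}

In $\R^6=\C^3$ we take data from a holomorphic curve $f(\z,t)$ with $f(0,t)=(\beta(t),0,0)$. That is, $v_0$ is the $\z$-derivative of $f$ regarded as a real vector. Then $v_0$ is null. Each complex coordinate $Y$ of $F$ satisfies
\begin{equation}\label{scalar}
Y_{\z\chi}=\frac12\Big((v\cdot\bar v)Y_t-(F_t\cdot\bar v)Y_\z-(F_t\cdot v)Y_\chi\Big).
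\end{equation}
It equals the corresponding coordinate of $f$ on $\chi=0$, and it is independent of $\chi$ on $\z=0$. Given the coefficients, (\ref{scalar}) determines the Taylor series of $Y$ from these data, on any time interval. For $F=F^\beta$ and $Q=2$ the equation becomes
\begin{equation}\label{linear}
Y_{\z\chi}=\z\chi Y_t-\frac12\beta'\chi Y_\z-\frac12\bar\beta'\z Y_\chi .
\end{equation}
We need a solution of (\ref{linear}) which separates the two sheets while $\beta$ moves.

\begin{lemma}\label{carrier}
For all large $j$, the solution of (\ref{linear}) with $Y=\z^j$ on $\chi=0$ and $Y=0$ on $\z=0$ has the form $\z^jG_j$, where $G_j\in\cA$ has no zero on $D\times\Lambda$.
\end{lemma}
{\it Proof:} Put $I^{(j)}U=\z^{-j}I_\z(\z^jU)$. Differentiation shows that $Y=\z^jG$ solves the problem if
$$
G=1-\frac{\beta'}2I_\chi(\chi G)+I_\chi\p_tI^{(j)}(\z\chi G)-\frac{\bar\beta'}2I^{(j)}\big(\z(G-1)\big).
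$$
The coefficients of $I^{(j)}U$ are those of $I_\z U$, multiplied by numbers in $[0,1]$ which tend to $0$ as $j\to\infty$. By Lemma \ref{operators}, the linear part of the right side is a Volterra operator, with a constant independent of $j$. For each fixed $G$ the last two terms tend to zero in $\cA$, by dominated convergence.

By (\ref{volterra}) we may pass to the limit in the Neumann series. So $G_j$ converges in $\cA$ to the solution of $G=1-\frac12\beta'I_\chi(\chi G)$. That solution is $\exp(-\beta'\chi^2/4)$, which has no zero. \hfill Q.E.D.

\medskip
\noindent{\it Proof of Theorem \ref{other}(b):} Split $\Lambda$ into three consecutive closed intervals $\Lambda_-,\Lambda_0,\Lambda_+$, such that $\beta$ and $\kappa$ are constant on $\Lambda_\pm$. Let $c(t)$ be Gevrey, equal to $1$ on $\Lambda_0$ and to $0$ near $t_\pm$. Fix an odd $j\geq3$ as in Lemma \ref{carrier}. For small $\gamma>0$, apply Proposition \ref{goursat2} to
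$$
f=\big(\beta(t)+\z^2,\ \e(t)\z,\ \gamma\,c(t)\z^j\big).
$$
With $S_\e=(\beta_0+\z^2,\e\z,0)$, this gives (a) and (b) of Proposition \ref{move}. At the origin the tangent plane is the second coordinate line, $\rho=\e^2$, and $F_{\z\z}$ is a normal vector of fixed length. This gives (c).

It remains to show that $F=(z,w,y)$ is injective at each time, when $\e_\pm$ and $\gamma$ are small. We first claim that
\begin{equation}\label{nonzero}
(w,y)\neq0\quad\mbox{whenever }\z\neq0 .
\end{equation}
Comparing the lowest powers of $\z$ in (\ref{scalar}) shows that $w$ is divisible by $\z$ and $y$ by $\z^j$.

The series $y$ depends smoothly on $(\e_-,\e_+,\gamma)$ and vanishes for $\gamma=0$. So as the parameters tend to zero, $y/\gamma$ converges in $\cA$ to a solution of (\ref{linear}). On $\Lambda_0$ this solution is $\z^jG_j$. By the maximum principle in $\z$, it follows that $y/(\gamma\z^j)\to G_j$ uniformly on $D\times\Lambda_0$. This proves (\ref{nonzero}) on $\Lambda_0$.

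On $\Lambda_-$ the solution does not depend on $\e_+$, and $w$ vanishes when $\e_-=0$. Since $\beta'=0$ there, the limit of $w/\e_-$ is the solution $\z$ of (\ref{linear}). Hence $w/(\e_-\z)\to1$ uniformly on $D\times\Lambda_-$. The same argument applies on $\Lambda_+$, and (\ref{nonzero}) follows.

By uniqueness, $z$ is even and $w,y$ are odd under $(\z,\chi)\mapsto(-\z,-\chi)$. So $e=z-\beta-\z^2$ is an even function on $D$, and its $C^2$ norm is small. Given $\z,\z'\in D$, put $m=(\z+\z')/2$ and $d=(\z-\z')/2$. The function $e(sm+rd)-e(sm-rd)$ of $(s,r)\in[0,1]^2$ vanishes for $s=0$ and for $r=0$. Integrating its mixed derivative gives
$$
|e(\z)-e(\z')|\leq2\sup|D^2e|\,|m|\,|d|=\frac12\sup|D^2e|\,|\z^2-\z'^2| .
$$
Therefore $z(\z)=z(\z')$ forces $\z'=\pm\z$. If $\z'=-\z\neq0$, then $F(\z)\neq F(\z')$ by (\ref{nonzero}) and oddness. So $F(\cdot,t)$ is an embedding. \hfill Q.E.D.

\vspace{.2in}
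\begin{center}
{\large\bf REFERENCES}
\end{center}
\footnotesize
\begin{description}
\item[{[Al]}] F. Almgren, Almgren's Big Regularity Paper, World Scientific, 2000.
\item[{[BK]}] R. Bamler and B. Kleiner, On the multiplicity one conjecture for mean curvature flows of surfaces, arXiv:2312.02106.
\item[{[B]}] K. Brakke, The Motion of a Surface by its Mean Curvature, Princeton Univ. Press, 1978.
\item[{[CL]}] J. Chen and J. Li, Singularity of mean curvature flow of Lagrangian submanifolds, Invent. Math. {\bf 156} (2004), 25--51.
\item[{[E]}] K. Ecker, Regularity Theory for Mean Curvature Flow, Birkh\"auser, 2004.
\item[{[GL]}] Y.-J. L. Guo and W. Littman, Null boundary controllability for semilinear heat equations, Appl. Math. Optim. {\bf 32} (1995), 281--316.
\item[{[HL]}] R. Harvey and H.B. Lawson, Calibrated geometries, Acta Math. {\bf 148} (1982), 47--157.
\item[{[HR]}] F. H\'elein and P. Romon, Weierstrass representation of Lagrangian surfaces in four-dimensional space using spinors and quaternions, Comment. Math. Helv. {\bf 75} (2000), 668--680.
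\item[{[J]}] B.F. Jones, A fundamental solution for the heat equation which is supported in a strip, J. Math. Anal. Appl. {\bf 60} (1977), 314--324.
\item[{[KT]}] K. Kasai and Y. Tonegawa, A general regularity theory for weak mean curvature flow, Calc. Var. PDE {\bf 50} (2014), 1--68.
\item[{[LS]}] Y. Li and G. Sz\'ekelyhidi, Singularity formations in Lagrangian mean curvature flow, arXiv:2410.22172.
\item[{[LSS]}] J. Lotay, F. Schulze and G. Sz\'ekelyhidi, Neck pinches along the Lagrangian mean curvature flow of surfaces, arXiv:2208.11054.
\item[{[N]}] A. Neves, Singularities of Lagrangian mean curvature flow: zero-Maslov class case, Invent. Math. {\bf 168} (2007), 449--484.
\item[{[Si1]}] L. Simon, Existence of surfaces minimizing the Willmore functional, Comm. Anal. Geom. {\bf 1} (1993), 281--326.
\item[{[Si2]}] L. Simon, Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$, Ann. of Math. {\bf 197} (2023), 1205--1234.
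\item[{[SS]}] M. Stolarski and W.-B. Su, Finite-time singularities of Lagrangian mean curvature flow with quantitatively precise dynamics, arXiv:2607.03152.
\item[{[Sz]}] G. Sz\'ekelyhidi, Generic neck pinch singularities along 2D Lagrangian mean curvature flow, arXiv:2602.15771.
\item[{[T]}] A. Tychonoff, Th\'eor\`emes d'unicit\'e pour l'\'equation de la chaleur, Mat. Sbornik {\bf 42} (1935), 199--216.
\item[{[Wh]}] B. White, Stratification of minimal surfaces, mean curvature flows, and harmonic maps, J. Reine Angew. Math. {\bf 488} (1997), 1--35.
\end{description}

\end{document}
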